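\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{remark}
\newtheorem{introremark}{Remark}[maintheorem]
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\Imut}{I_{\mathrm{mut}}}
\newcommand{\Ifr}{I_{\mathrm{fr}}}
\newcommand{\cale}{\mathcal{E}}

\title{Shortest unitriangular factorisations of integer matrices}
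\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For each $n\geq 4$, we determine how many unitriangular factors are needed to express every matrix in $\SL_n(\Z)$. The answer is five for $n=4,5$ and four for $n\geq 6$. For $\SL_3(\Z)$ we show that the answer is six or seven, and that $21$ elementary matrices suffice. The factorisations come from integral points on cluster varieties of types $E_7^{(1,1)}$ and $E_8^{(1,1)}$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Unitriangular factorisations}
Let $R$ be a commutative ring and let $n\geq2$. Write $U^+(R)$ and $U^-(R)$ for the groups of upper and lower triangular $n\times n$ matrices with all diagonal entries equal to $1$. A \emph{unitriangular factorisation of length $k$} is an equality
\[
    \SL_n(R)=U^+(R)\,U^-(R)\,U^+(R)\cdots \qquad (k\text{ factors}).
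\]
Conjugation by an antidiagonal matrix interchanges the two groups, so it does not matter which comes first.

Over a field, and more generally over a ring of stable rank one, there is a factorisation of length four \cite{DV,VSS}. Over Euclidean rings there may be none of any length. This happens for $\SL_2(\Z)$, because continued fractions can be arbitrarily long. By a theorem of van der Kallen \cite{vdK}, it also happens for $\SL_3(\C[x])$. A factorisation of $\SL_n(\Z)$ must therefore depend on finer arithmetic than the Euclidean algorithm.

\subsection{The length problem over the integers}
From now on $U^\pm=U^\pm(\Z)$, and $\ell(n)$ denotes the least length of a unitriangular factorisation of $\SL_n(\Z)$. Thus $\ell(2)=\infty$.

In 1983, Carter--Keller \cite{CK83} proved that $\SL_n(\Z)$ is boundedly generated by elementary matrices for $n\geq3$, so that $\ell(n)$ is finite. They later showed that $48$ elementary matrices suffice for $\SL_3(\Z)$ \cite{CK84}. The refinements of their method known to us still need more than thirty; see \cite{Nica,KPV} for discussion. Dennis--Vaserstein \cite{DV} began the systematic study of the lengths. They proved that $\ell(n+1)\leq\ell(n)$, and that $\ell(n)\leq6$ for large $n$. Laffey showed that $n\geq82$ is large enough (see \cite[\S2]{VSS}). In the other direction, diagonal matrices give $\ell(n)\geq4$. The problem of finding the shortest factorisation, and its history in $K$-theory, group theory and computational linear algebra, are surveyed by Vavilov--Smolensky--Sury \cite[\S\S1--4]{VSS}.

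\subsection{Main results}
We solve the problem for all $n\geq4$, and to within one factor for $n=3$.

\begin{maintheorem}\label{thm:length}
The lengths $\ell(n)$ satisfy the following.
\begin{enumerate}
    \item[(i)] If $n\geq6$, then $\ell(n)=4$.
    \item[(ii)] If $n=4$ or $n=5$, then $\ell(n)=5$.
    \item[(iii)] If $n=3$, then $6\leq\ell(n)\leq7$.
\end{enumerate}
\end{maintheorem}

\begin{introremark}
Equivalently, for $(n,k)\neq(3,6)$, the group $\SL_n(\Z)$ has a unitriangular factorisation of length $k$ if and only if
\[
    (n-2)(k-3)\geq4.
\]
No unproved hypothesis is used.
\end{introremark}

Theorem~\ref{thm:length} also bounds the width of $\SL_n(\Z)$ with respect to two other generating sets.

\begin{maintheorem}\label{thm:width}
The following statements hold.
\begin{enumerate}
    \item[(i)] Every matrix in $\SL_3(\Z)$ is a product of at most $21$ elementary matrices.
    \item[(ii)] If $n\geq4$, then every matrix in $\SL_n(\Z)$ is a product of three unipotent integer matrices, and three cannot be replaced by two.
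\end{enumerate}
\end{maintheorem}

We have not been able to decide the pair $(n,k)=(3,6)$. We expect it to obey the same rule as the others.

\begin{conjecture}
We have $\ell(3)=7$.
\end{conjecture}

\subsection{Proof overview and organization}
Since $\ell(n)$ is nonincreasing, the upper bounds reduce to the three solutions
\[
    (n,k)=(3,7),\ (4,5),\ (6,4)
\]
of $(n-2)(k-3)=4$. In Section~\ref{sec:minors}, we spend one factor on making the leading principal minors $c_1,\ldots,c_{n-1}$ of a given matrix pairwise coprime. Its double coset modulo $U^-$ and $U^+$ is then determined by the $c_i$ together with one residue class modulo each $c_i$. We must realise these data by a product of the remaining $k-3$ factors.

In Section~\ref{sec:cluster}, we use the cluster structure of Shen--Weng \cite{SW} on the space of such products. Its frozen variables are the principal minors. Any seed turns our problem into a system of congruences, one for each vertex of its quiver (Proposition~\ref{prop:points}). In the three cases above, the quiver has type $E_8^{(1,1)}$, $E_7^{(1,1)}$ and $E_8^{(1,1)}$ respectively. A theorem of Felikson--Tumarkin \cite{FT} then gives a double arrow along which repeated mutation multiplies an exchange coefficient by arbitrary powers of a nontrivial monomial $M$.

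In rank two, the use of this recursion to construct integral points goes back to Mordell \cite{Mordell} and Schinzel \cite{Schinzel}. De Saint Germain--Zhang \cite{dSGZ} interpreted it as the evaluation of a distant cluster with non-inverted frozen variables. Our Lemma~\ref{lem:twist} is their recursion for the surfaces $xyz=ax^2+by^2+c$, carried out inside a larger seed.

In Section~\ref{sec:upper}, we solve the congruences. Dirichlet's theorem handles all but one of them. The last asks that a given number be a suitable power of $M$ modulo a prime. We avoid Artin's primitive root conjecture by running the construction ten times and applying the method of Gupta--Murty \cite{GM} and Heath-Brown \cite{HB}, which shows that one of the ten attempts succeeds. Primitive roots were used to obtain short factorisations over rings with infinitely many units by Cooke--Weinberger \cite{CW} and Vsemirnov \cite{Vsemirnov}. Here the powers of $M$ take the place of the units that $\Z$ lacks.

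Section~\ref{sec:lower} proves the lower bounds. A factorisation that is too short would make $\GL_2(\Z)$ a bounded product of matrices with eigenvalues $\pm1$, and a quasimorphism rules this out. Section~\ref{sec:applications} contains the proof of Theorem~\ref{thm:width} and an extension to Chevalley groups. Our conventions on seeds, and the facts that we quote about them, are in Appendix~\ref{sec:appendix}.

\section{The arithmetic of principal minors}\label{sec:minors}
In this section, we describe the double cosets of matrices with coprime principal minors, and show that one unitriangular factor brings any matrix into such a double coset.

\subsection{Double cosets}
For an $n\times n$ matrix $g$, let $\Delta_i(g)$ be the minor in rows and columns $1,\ldots,i$, with $\Delta_0=1$. For $1\leq i<n$, let $\tau_i(g)$ be the minor in rows $1,\ldots,i-1,i+1$ and columns $1,\ldots,i$, and put $\sigma_i(g)=\tau_i(g^{\mathsf T})$. The Desnanot--Jacobi identity reads
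\begin{equation}\label{eq:DJ}
    \Delta_{i-1}\Delta_{i+1}=\Delta_i\Delta_i^*-\sigma_i\tau_i,
\end{equation}
where $\Delta_i^*$ is the minor in rows and columns $1,\ldots,i-1,i+1$. In particular, if $g\in\SL_n(\Z)$ and the $\Delta_i(g)$ are pairwise coprime, then $\tau_i(g)$ is invertible modulo $\Delta_i(g)$.

Multiplying $g$ on the left by a lower unitriangular matrix, or on the right by an upper one, preserves $\Delta_i$ and changes $\tau_i$ by a multiple of $\Delta_i$.

\begin{lemma}\label{lem:coset}
Let $g,g'\in\SL_n(\Z)$, and let $c_1,\ldots,c_{n-1}$ be nonzero pairwise coprime integers. Suppose that
\[
    \Delta_i(g)=\Delta_i(g')=c_i,\qquad \tau_i(g)\equiv\tau_i(g')\pmod{c_i}\qquad(1\leq i<n).
\]
Then $g'\in U^-gU^+$.
\end{lemma}

\begin{proof}
By Gaussian elimination, there are unique $v\in U^-(\Q)$ and $u\in U^+(\Q)$ with $g'=vgu$. It therefore suffices to find such matrices over $\Z_{(p)}$ for each prime $p$.

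Put $c_0=c_n=1$, and choose $i$ with $1\leq i<n$ so that $p\nmid c_j$ for all $j\neq i$. Elimination over $\Z_{(p)}$ makes $g$ and $g'$ block diagonal, with a $2\times2$ block in rows $i,i+1$ and the entry $c_j/c_{j-1}$ in each other row $j$. The two $2\times2$ blocks have the same upper left entry $c_i/c_{i-1}$ and the same determinant $c_{i+1}/c_{i-1}\in\Z_{(p)}^\times$. Their lower left entries are both congruent to $\tau_i(g)/c_{i-1}$ modulo $c_i$. Hence a lower unitriangular row operation makes their first columns equal. This column is primitive and the determinants agree, so the second columns now differ by a multiple of the first.
\end{proof}

\subsection{Coprime minors}
Fix $g\in\SL_n(\Z)$. We identify $U^-$ with $\Z^d$, where $d=n(n-1)/2$, by means of the entries below the diagonal. Then $D_i(v)=\Delta_i(gv)$ is a polynomial in $d$ variables.

\begin{lemma}\label{lem:coprime}
For each integer $N>1$, there is $v\in U^-$ such that $D_1(v),\ldots,D_{n-1}(v)$ are pairwise coprime and prime to $N$, and $|D_i(v)|>1$ whenever the polynomial $D_i$ is nonconstant. If $D_i$ is constant, then $D_i=\pm1$.
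\end{lemma}

\begin{proof}
Set $D=D_1\cdots D_{n-1}$. For each prime $p$, there is $v$ with $p\nmid D(v)$. Indeed, over $\F_p$ we can make the upper left entry nonzero by adding a later column to the first, and then continue with the Schur complement. This proves the last assertion.

Let $Z\subset\C^d$ be the locus where at least two of the $D_i$ vanish. The equations $\Delta_i=0$ define distinct irreducible Schubert divisors in the complex flag variety, and the map sending $v$ to the flag of columns of $gv$ is an open embedding of $\C^d$. Thus $Z$ has codimension at least two.

By the Chinese remainder theorem, there is $v_0\in\Z^d$ with $D(v_0)$ prime to $N$. In particular $v_0\notin Z$. For the same reason, the set of $w\in N\Z^d$ with $D(v_0+w)$ prime to $D(v_0)$ contains a coset of a subgroup of finite index, and so is Zariski dense. We may therefore choose such a $w$ for which the line $v_0+\C w$ misses $Z$, and every nonconstant $D_i$ is nonconstant on this line.

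No two of the polynomials $D_i(v_0+Tw)\in\Z[T]$ have a common root. Hence there is an integer $E\neq0$ that is divisible by every common divisor of two of their values at an integer. A prime dividing $N$ divides no value of $D(v_0+Tw)$. Any prime fails to divide the value at $T=0$ or the value at $T=1$. A large integer $T$ in a suitable class modulo $E$ now gives the required $v=v_0+Tw$.
\end{proof}

\subsection{Raising the rank}
The next lemma is \cite[Lemma~7]{DV}. We recall the argument of Tavgen \cite{Tavgen}, which is used again in Section~\ref{sec:applications}.

\begin{lemma}\label{lem:rank}
We have $\ell(n+1)\leq\ell(n)$.
\end{lemma}

\begin{proof}
We may assume that $\ell(n)$ is finite. Let $X=U^+U^-\cdots\subset\SL_{n+1}(\Z)$, with $\ell(n)$ factors. Let $H$ be the copy of $\SL_n(\Z)$ in the upper left or lower right corner. Then $U^\pm=(H\cap U^\pm)V^\pm$, where $V^\pm$ are the unipotent radicals of the corresponding opposite parabolic subgroups. Since $H$ normalises $V^\pm$, we can collect the factors from $H$ on the left and obtain $X=HV^+V^-\cdots$. Thus $HX=X$. The two copies $H$ generate $\SL_{n+1}(\Z)$, so $X$ is the whole group.
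\end{proof}

\section{Cluster algebras and products of braid matrices}\label{sec:cluster}
In this section, we give a criterion for a product of braid matrices to realise prescribed minors, and construct the seeds to which the criterion will be applied. We use the notation of Appendix~\ref{sec:appendix}.

\subsection{The initial seed}
For $1\leq i<n$, let $B_i(z)$ be the identity matrix with the block in rows and columns $i,i+1$ replaced by $\left(\begin{smallmatrix}z&-1\\1&0\end{smallmatrix}\right)$. Fix a word $\bi=(i_1,\ldots,i_m)$ containing every letter $1,\ldots,n-1$, and set
\[
    R=\Z[z_1,\ldots,z_m],\qquad g_j=B_{i_1}(z_1)\cdots B_{i_j}(z_j),\qquad B_\bi(z)=g_m.
\]
Right multiplication by $B_i(z)$ preserves $\Delta_{i'}$ and $\tau_{i'}$ for $i'\neq i$, and
\begin{equation}\label{eq:step}
    \Delta_i(gB_i(z))=z\Delta_i(g)+\sigma_i(g),\qquad \sigma_i(gB_i(z))=-\Delta_i(g).
\end{equation}

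Put $I=\{1,\ldots,m\}$ and $x_j=\Delta_{i_j}(g_j)$. Let $j^+$ be the next position after $j$ carrying the letter $i_j$. If there is none, put $j^+=\infty$ and declare $j$ frozen. Writing $f(i)$ for the last position of the letter $i$, we have
\[
    x_{f(i)}=\Delta_i(B_\bi(z)).
\]
Draw an arrow $j\to j^+$ for each mutable $j$. Draw an arrow $k\to j$ whenever $|i_j-i_k|=1$ and $j<k<j^+<k^+$. These arrows define the entries $b_{jk}$ with at least one mutable index. For $f=f(i)$ and $j$ frozen, put $b_{fj}=1$ if $j<f$ and $i_j=i\pm1$, and $b_{fj}=0$ otherwise. We call the resulting seed $\Sigma_\bi$.

The row of $f=f(i)$ has the entry $-1$ at the previous position of $i$, and the entry $1$ at the last positions of $i-1$ and $i+1$ before $f$, whenever these positions exist. Its other entries vanish. Thus, in $\Sigma_\bi$,
\begin{equation}\label{eq:Yf}
    Y_f=\frac{\Delta_{i-1}(g_f)\,\Delta_{i+1}(g_f)}{\Delta_i(g_{f-1})}.
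\end{equation}

\begin{theorem}[Shen--Weng \cite{SW}]\label{thm:SW}
The ring obtained from $\C[z_1,\ldots,z_m]$ by inverting the frozen variables is the upper cluster algebra of $\Sigma_\bi$. In particular, for every seed obtained from $\Sigma_\bi$ by mutations, each $z_j$ is a Laurent polynomial over $\C$ in the variables of that seed.
\end{theorem}

The formulation in these coordinates can be found in \cite[Section~4]{GKSS}. We need a version over $\Z$ that does not invert the frozen variables, and that keeps track of the minors $\tau_i$.

\begin{proposition}\label{prop:laurent}
Let $(x,b)$ be any seed obtained from $\Sigma_\bi$ by mutations.
\begin{enumerate}
    \item We have $R\subset\Z[x_f:f\in\Ifr][x_j^{\pm1}:j\in\Imut]$.
    \item For $f=f(i)$, we have $\tau_i(B_\bi(z))-Y_f\in x_f\,\Z[x_f][x_j^{\pm1}:j\neq f]$.
\end{enumerate}
\end{proposition}

\begin{proof}
Consider first the initial seed. By \eqref{eq:step},
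\[
    x_j=z_j\Delta_{i_j}(g_{j-1})+\sigma_{i_j}(g_{j-1}),
\]
and $\Delta_{i_j}(g_{j-1})$ is either $1$ or a mutable variable. Induction on $j$ gives (1). Hence the valuations $\ord_p$ and $\ord_f$ of Lemma~\ref{lem:valuations} are nonnegative on $R$. They do not depend on the seed, so Theorem~\ref{thm:SW} gives (1) in general.

By (1), assertion (2) amounts to $\ord_f(\tau_i(B_\bi(z))-Y_f)>0$. We have $\tau_i(B_\bi(z))=\tau_i(g_f)$ and $\sigma_i(g_f)=-\Delta_i(g_{f-1})$. In the initial seed, \eqref{eq:DJ} and \eqref{eq:Yf} therefore give
\[
    \tau_i(B_\bi(z))-Y_f=-x_f\,\Delta_i^*(g_f)/\Delta_i(g_{f-1}),
\]
which has positive valuation. Lemma~\ref{lem:valuations}(2) carries this to every other seed.
\end{proof}

\subsection{Integral points}
We allow rational numbers in a congruence when their denominators are prime to the modulus. The following criterion is an arithmetic form of the description of upper bounds in \cite[Lemma~4.1]{BFZ}.

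\begin{proposition}\label{prop:points}
Let $(x,b)$ be a seed obtained from $\Sigma_\bi$ by mutations, and let $h\in\SL_n(\Z)$. Put $r_j=-1$ for $j\in\Imut$ and $r_{f(i)}=\tau_i(h)$. Suppose that there are nonzero pairwise coprime integers $(\xi_j)_{j\in I}$ with $\xi_{f(i)}=\Delta_i(h)$ for all $i$, such that
\begin{equation}\label{eq:congruence}
    Y_j(\xi)=\prod_{k\in I}\xi_k^{b_{jk}}\equiv r_j\pmod{\xi_j}\qquad(j\in I).
\end{equation}
Then $h\in U^-B_\bi(\zeta)U^+$ for some $\zeta\in\Z^m$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:laurent}(1), the substitution $x_j\mapsto\xi_j$ defines a homomorphism $R\to\Q$, that is, a point $\zeta\in\Q^m$. We show that $\zeta$ is integral at each prime $p$. This is clear unless $p\mid\xi_k$ for some mutable $k$, which is then unique. Set
\[
    S=\Z[x_f:f\in\Ifr][x_j^{\pm1}:j\in\Imut,\ j\neq k],\qquad P=P_k^++P_k^-=x_kx_k'.
\]
An element of $R$ can be written as
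\[
    \sum_a\psi_ax_k^a=\sum_a\psi_aP^a(x_k')^{-a},\qquad\psi_a\in S.
\]
Proposition~\ref{prop:laurent}(1), applied to the mutated seed, gives $\psi_aP^a\in S$ for all $a$. Hence $R\subset S[x_k,x_k']$. The elements of $S$ take $p$-integral values at $\xi$, and $x_k'$ takes an integer value by \eqref{eq:congruence} for $j=k$. Thus $\zeta\in\Z^m$.

By construction, $\Delta_i(B_\bi(\zeta))=\Delta_i(h)$. Proposition~\ref{prop:laurent}(2) and \eqref{eq:congruence} give $\tau_i(B_\bi(\zeta))\equiv\tau_i(h)$ modulo $\Delta_i(h)$. We conclude by Lemma~\ref{lem:coset}.
\end{proof}

\subsection{Three words}\label{subsec:words}
Until the end of Section~\ref{sec:upper}, the pair $(n,\bi)$ is one of the following.
\[
\begin{array}{c|l|c|c|c}
    n & \bi & q & \text{mutable quiver} & \text{type}\\ \hline
    3 & (1,2)^6 & 4 & 2\times5\text{ grid} & E_8^{(1,1)}\\
    4 & (1,2,3)^4 & 2 & 3\times3\text{ grid} & E_7^{(1,1)}\\
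    6 & (1)(2,1)(3,2,1)(4,3,2,1)(5,4,3,2,1) & 1 & \text{triangular grid} & E_8^{(1,1)}
\end{array}
\]
In each case the mutable vertices span a grid of oriented triangles. These are the standard quivers of $\mathrm{Gr}(3,9)$, of $\mathrm{Gr}(4,8)$ and of the base affine space of $\SL_6$. Their types are recorded in \cite[Proposition~12.11 and the discussion after Problem~12.12]{FST}.

Each word is a concatenation of $q$ reduced words for the longest permutation in $S_n$. For $n=4$, one first interchanges the sixth and seventh letters, whose matrices commute, to obtain $(1,2,3,1,2,1)(3,2,3,1,2,3)$.

\begin{proposition}\label{prop:seed}
For each frozen vertex $f_0$, there is a seed obtained from $\Sigma_\bi$ by mutations which has two mutable vertices $s,t$ with $b_{st}=2$ and the following properties. Here $\phi_j=b_{js}+b_{jt}$ for $j\notin\{s,t\}$.
\begin{enumerate}
    \item For $j\notin\{s,t\}$, we have $b_{js}\geq0$ and $\phi_j\geq0$. If $b_{jt}\neq0$, then $b_{js}>0$.
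    \item We have $\phi_{f_0}>0$.
    \item For each frozen $f$, the integers $(b_{fj})_{j\in\Imut}$ have greatest common divisor $1$.
    \item The graph $\Gamma$ on $\Imut$ whose edges are the pairs with $|b_{jk}|=1$ is connected.
\end{enumerate}
\end{proposition}

\begin{proof}
In $\Sigma_\bi$, each frozen vertex is joined to a mutable one by a single arrow. The greatest common divisor in (3) is invariant under mutation, so (3) holds in every seed.

Given mutable $s,t$ with $b_{st}=2$, we call \emph{twisting} the operation of mutating at $s$ and then interchanging the labels $s$ and $t$. It preserves the condition $b_{st}=2$, and acts on each pair $(\alpha,\beta)=(b_{js},b_{jt})$ by
\[
    T(\alpha,\beta)=(\beta+2[\alpha]_+,\,-\alpha).
\]
For $\alpha\geq0$, this is
\begin{equation}\label{eq:T}
    T(\alpha,\beta)=(\alpha+\phi,\,\beta-\phi),\qquad\phi=\alpha+\beta.
\end{equation}
The fixed points of $T$ are the pairs with $\alpha=-\beta\geq0$. Every other orbit enters the set $C=\{\alpha\geq0,\ \alpha+\beta>0\}$. Indeed, if $\alpha\geq0>\alpha+\beta$, then the first coordinate eventually becomes negative. If $\alpha<0$, then either $T(\alpha,\beta)=(\beta,-\alpha)$ lies in $C$, or $\beta<0$ and $T^2(\alpha,\beta)=(-\alpha,-\beta)$ does. By \eqref{eq:T}, an orbit that enters $C$ stays there, and its first coordinate tends to infinity.

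By Theorem~\ref{thm:FT}(2), there is a seed with $b_{st}=2$ in which $(b_{f_0s},b_{f_0t})$ is not fixed by $T$. After sufficiently many twists, (1) and (2) hold.

It remains to prove (4). The mutable quiver is connected, and $|b_{jk}|\leq2$ for all mutable $j,k$ in every seed by Theorem~\ref{thm:FT}(1). So it suffices to join the ends of each double arrow by a path in $\Gamma$. Let $b_{jk}=2$. For any other mutable $a$, the pair $(b_{aj},b_{ak})$ has a bounded $T$-orbit, whence
\begin{equation}\label{eq:fixed}
    b_{aj}=-b_{ak}\geq0.
\end{equation}
By connectedness, this number is nonzero for some $a$. If it were $2$, then $j,k,a$ would form an oriented triangle of double arrows. Applying \eqref{eq:fixed} to all three sides shows that no further mutable vertex is adjacent to this triangle, contradicting connectedness. So the number is $1$, and $j,a,k$ is a path in $\Gamma$.
\end{proof}

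\begin{lemma}\label{lem:twist}
Take a seed as in Proposition~\ref{prop:seed}, and twist it $e\geq0$ times. Let $Y_j^{(e)}$ be the monomials of the resulting seed. For any tuple $\xi$ of nonzero numbers, put $M=\prod_{j\neq s,t}\xi_j^{\phi_j}$. Then
\[
    Y_s^{(e)}(\xi)=M^{-e}\,Y_s(\xi),\qquad Y_t^{(e)}(\xi)=M^e\,Y_t(\xi),
\]
and $Y_j^{(e)}(\xi)=(\xi_s/\xi_t)^{e\phi_j}\,Y_j(\xi)$ for $j\neq s,t$.
\end{lemma}

\begin{proof}
By \eqref{eq:T}, each twist adds $(\phi_j,-\phi_j)$ to $(b_{js},b_{jt})$. In particular, the inequalities $b_{js}\geq0$ persist. For $j,k\notin\{s,t\}$ we thus have $b_{js}\geq0\geq b_{sk}$, so mutation at $s$ does not change $b_{jk}$.
\end{proof}

\section{Existence of short factorisations}\label{sec:upper}
In this section, we solve the system \eqref{eq:congruence} and deduce the upper bounds in Theorem~\ref{thm:length}.

\subsection{All congruences but one}
Fix a seed as in Proposition~\ref{prop:seed}. Let $N_0$ be a positive integer divisible by every prime up to $2\max|b_{jk}|+1$. In particular, $30\mid N_0$.

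\begin{lemma}\label{lem:dirichlet}
Let $h\in\SL_n(\Z)$, and suppose that the integers $\xi_{f(i)}=\Delta_i(h)$ are pairwise coprime and prime to $N_0$. There are integers $\xi_j$ for $j\in\Imut\setminus\{t\}$, and an integer $u$, with the following properties, where $N=\prod_{j\neq t}|\xi_j|$.
\begin{enumerate}
    \item The $\xi_j$ with $j\neq t$ are pairwise coprime and prime to $N_0$, and $u(u^2-1)$ is prime to $N$.
    \item If $\xi_t\equiv u\pmod N$, then \eqref{eq:congruence} holds for all $j\neq t$.
    \item The number $\theta=Y_t(\xi)$, which does not involve $\xi_t$, satisfies $|\theta|\equiv3\pmod4$.
\end{enumerate}
\end{lemma}

\begin{proof}
Order the mutable vertices by nonincreasing distance from $t$ in $\Gamma$, and put the frozen vertices before them. We go through the vertices $j\neq t$ in this order. Once $\xi_j$ is known, we prescribe an invertible residue $\rho_k$ modulo $\xi_j$ for each later mutable $\xi_k$. We require that these residues force the congruence \eqref{eq:congruence} at $j$, and that $\rho_t^2-1$ be prime to $\xi_j$. The integer $u$ is then obtained from the residues $\rho_t$ by the Chinese remainder theorem.

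\textbf{Case 1:} $j$ is frozen. The class $r_j$ is invertible by \eqref{eq:DJ}, so Proposition~\ref{prop:seed}(3) gives invertible residues satisfying the congruence. If $b_{jt}=0$, replace $\rho_t$ by $2$. Otherwise $b_{js}>0$, and for any unit $\lambda$ we may replace $(\rho_s,\rho_t)$ by
\[
    (\rho_s\lambda^{-b_{jt}},\ \rho_t\lambda^{b_{js}}).
\]
Modulo a prime $p\mid\xi_j$, at most $2b_{js}<p-1$ values of $\lambda$ make the second entry $\pm1$. Hence a suitable $\lambda$ exists.

In the other two cases $j$ is mutable. By Dirichlet's theorem, we can take $\xi_j$ to be an arbitrarily large prime with the residues prescribed so far.

\textbf{Case 2:} $j$ has distance at least two from $t$. There is a later vertex $k\neq t$ with $b_{jk}=\pm1$. Put $\rho_t=2$, give the residue $1$ to the later vertices other than $k$ and $t$, and solve the congruence for $\rho_k$.

\textbf{Case 3:} $j$ has distance one from $t$. Then $b_{jt}=\pm1$, so $j\neq s$ and $b_{js}>0$. Since $b_{st}=2$, the vertex $s$ has distance at least two from $t$, and the prime $\xi_s$ has already been chosen. Therefore the rational number
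\[
    \eta=\prod_{k\text{ before }j}\xi_k^{b_{jk}}
\]
is not $\pm1$. Take $\xi_j$ so large that $\eta\not\equiv\pm1\pmod{\xi_j}$. Give the residue $1$ to the later vertices other than $t$, and define $\rho_t$ by $\eta\rho_t^{b_{jt}}\equiv-1$. Then $\rho_t\not\equiv\pm1$.

This proves (1) and (2). The last vertex $j$ before $t$ falls under Case 3, so $\xi_j$ occurs in $\theta$ with exponent $\pm1$. All the moduli used above are odd, and we may also prescribe $\xi_j$ modulo $4$. One of the two choices gives (3).
\end{proof}

\subsection{The last congruence}
We use the following consequence of \cite[Lemma~1]{HB}. If $16\mid v$, if $u\equiv3\pmod4$, and if both $u$ and $(u-1)/2$ are prime to $v$, then there are $\gg X/(\log X)^2$ primes $p\leq X$ such that $p\equiv u\pmod v$ and all prime factors of $(p-1)/2$ exceed $p^{1/4}$. The next lemma follows from this by the argument of \cite{GM,HB}.

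\begin{lemma}\label{lem:artin}
Let $M_1,\ldots,M_{10}$ be pairwise coprime integers with $|M_a|>1$. Let $v$ be an odd positive integer, let $u(u-1)$ be prime to $v$, and let $L\geq1$. There are infinitely many primes $p$ with $p\equiv3\pmod4$ and $p\equiv u\pmod v$ for which some $M_a^{2L}$ generates the group of squares in $\F_p^\times$.
\end{lemma}

\begin{proof}
We may assume that $u\equiv3\pmod{16}$. Consider the primes $p\leq X$ given by the quoted result for the modulus $16v$. For each of them, $(p-1)/2$ is odd and has at most three prime factors.

Suppose that, for one such factor $\pi$, four of the $M_a$ are nonzero $\pi$th powers modulo $p$. They generate a group of order at most $(p-1)/\pi<X^{3/4}$. By the pigeonhole principle, $p$ divides the numerator of $\prod M_a^{e_a}-1$, where the product is over these four indices, $|e_a|\leq X^{3/16}$, and not all $e_a$ vanish. There are $O(X^{3/4})$ such numerators. Each is nonzero and has $O(X^{3/16})$ prime factors. So only $O(X^{15/16})$ primes $p$ behave in this way.

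Discard these primes, and also those with $p\leq L^4$ or $p\mid M_1\cdots M_{10}$. For each remaining $p$, at most nine of the $M_a$ are $\pi$th powers for some prime $\pi\mid(p-1)/2$. For any other index $a$, the order of $M_a^2$ is $(p-1)/2$. This order is prime to $L$, because its prime factors exceed $p^{1/4}>L$.
\end{proof}

\begin{theorem}\label{thm:braid}
For each of the three words in Section~\ref{subsec:words},
\[
    \SL_n(\Z)=U^-\,B_\bi(\Z^m)\,U^+U^-.
\]
\end{theorem}

\begin{proof}
Fix $g\in\SL_n(\Z)$, and let $D_i$ be the polynomials of Lemma~\ref{lem:coprime}. If all of them are constant, then $\Delta_i(g)=\pm1$ for all $i$. In that case Proposition~\ref{prop:points} applies to $h=g$, with $\xi_j=1$ for all mutable $j$. We therefore assume that some $D_{i_0}$ is nonconstant. Take the seed given by Proposition~\ref{prop:seed} for $f_0=f(i_0)$, and choose $N_0$ as above.

For $a=1,\ldots,10$ in turn, apply Lemma~\ref{lem:coprime} with the modulus $N_0N_1\cdots N_{a-1}$ to obtain $v_a\in U^-$. Then apply Lemma~\ref{lem:dirichlet} to $h_a=gv_a$, with this modulus in place of $N_0$. Denote the resulting data by $\xi_{a,j}$, $u_a$, $N_a$ and $\theta_a$, and set
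\[
    M_a=\prod_{j\neq s,t}\xi_{a,j}^{\phi_j}.
\]
The $N_a$ are odd and pairwise coprime, so the $M_a$ are pairwise coprime integers. Since $\phi_{f_0}>0$ and $|\xi_{a,f_0}|>1$, we have $|M_a|>1$.

By Lemma~\ref{lem:dirichlet}(3), $|\theta_a|$ is a rational square times a positive divisor $d_a$ of $N_a$ with $d_a\equiv3\pmod4$. Let $\varepsilon_a=\pm1$. If $p\equiv3\pmod4$ is prime and $p\equiv\varepsilon_au_a\pmod{N_a}$, then quadratic reciprocity gives
\[
    \Bigl(\frac{-\theta_a}{p}\Bigr)
    =\operatorname{sgn}(\theta_a)\Bigl(\frac{p}{d_a}\Bigr)
    =\varepsilon_a\operatorname{sgn}(\theta_a)\Bigl(\frac{u_a}{d_a}\Bigr).
\]
We choose $\varepsilon_a$ so that this symbol is $1$.

Put $v=N_1\cdots N_{10}$, let $L$ be the order of $(\Z/v\Z)^\times$, and choose $u\equiv\varepsilon_au_a\pmod{N_a}$ for all $a$. By Lemma~\ref{lem:dirichlet}(1), $u(u-1)$ is prime to $v$. Lemma~\ref{lem:artin} gives a prime $p$ and an index $a$ such that $M_a^{2L}$ generates the squares modulo $p$. As $-\theta_a$ is a nonzero square, there is a multiple $e\geq0$ of $L$ with
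\[
    \theta_aM_a^e\equiv-1\pmod p.
\]

Set $\xi_j=\xi_{a,j}$ for $j\neq t$, and $\xi_t=\varepsilon_ap$. These integers are pairwise coprime, and $\xi_t\equiv u_a\pmod{N_a}$. We check \eqref{eq:congruence} for $h_a$ in the seed twisted $e$ times. By Lemma~\ref{lem:twist}, the congruence at $t$ is the one just displayed. For $j\neq t$, the same lemma shows that $Y_j^{(e)}(\xi)/Y_j(\xi)$ is the $e$th power of a unit modulo $\xi_j$. This is $1$ modulo $\xi_j$, since $\xi_j\mid v$ and $L\mid e$. So the congruence at $j$ follows from Lemma~\ref{lem:dirichlet}(2). Proposition~\ref{prop:points} now gives $gv_a\in U^-B_\bi(\Z^m)U^+$.
\end{proof}

\begin{corollary}\label{cor:upper}
We have $\ell(3)\leq7$, $\ell(4)\leq5$ and $\ell(6)\leq4$.
\end{corollary}

\begin{proof}
The matrix $B_i(z)$ is the elementary matrix with entry $z$ in position $(i,i+1)$, followed by the signed transposition $B_i(0)$. Along a reduced word, moving all the signed transpositions to the right leaves only upper triangular elementary matrices. Hence
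\[
    B_\bi(\Z^m)\subset U^+w_1U^+w_2\cdots U^+w_q
\]
for certain fixed antidiagonal matrices $w_1,\ldots,w_q\in\SL_n(\Z)$. Each $w_j$ conjugates $U^\pm$ to $U^\mp$. Theorem~\ref{thm:braid} therefore gives
\[
    \SL_n(\Z)=(U^-U^+\cdots)\,w_1\cdots w_q,
\]
with $q+3$ alternating factors in the parentheses. Multiplying on the right by $(w_1\cdots w_q)^{-1}$ shows that $\ell(n)\leq q+3$.
\end{proof}

\section{Lower bounds}\label{sec:lower}
In this section, we prove the lower bounds in Theorem~\ref{thm:length} by reducing to a lattice of rank two.

\subsection{A distance in rank two}
Let $P$ be a free abelian group of rank two, and let $\cale\subset\GL(P)$ be the set of automorphisms whose eigenvalues lie in $\{\pm1\}$. An automorphism that fixes a nonzero vector or linear form up to sign belongs to $\cale$. For primitive linear forms $\lambda,\mu\colon P\to\Z$, let $d(\lambda,\mu)$ be the least $r$ such that $\mu=\lambda\circ\gamma$ with $\gamma\in\cale^r$. This is a metric.

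\begin{lemma}\label{lem:distance}
The metric $d$ is unbounded. We have $d(\lambda,\mu)\leq1$ in each of the following cases.
\begin{enumerate}
    \item The forms $\lambda,\mu$ are a basis of $P^*$.
    \item Both forms take values in $\{\pm1\}$ at the same vector.
    \item We have $\lambda=\nu\circ\pi$ and $\mu=\nu\circ\pi'$, where $\pi,\pi'\colon P\to Q$ are isomorphisms that agree on a nonzero vector, and $\nu\in Q^*$.
\end{enumerate}
\end{lemma}

\begin{proof}
The group $\GL(P)$ is non-elementary hyperbolic, so it has a nonzero homogeneous quasimorphism $\psi$ \cite{EF}. Such a function is unbounded and invariant under conjugation. If $\gamma\in\cale$, then $\gamma^2$ is unipotent and hence conjugate to its inverse in $\GL(P)$. Thus $\psi$ vanishes on $\cale$, and is bounded on each set $\cale^r$. The stabiliser of $\lambda$ lies in $\cale$, so $d(\lambda,\lambda\circ\gamma)\leq r$ implies $\gamma\in\cale^{r+1}$. Therefore $d$ is unbounded.

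In (1), use the involution that interchanges the two forms. In (2), use an automorphism that fixes the vector up to the appropriate sign and maps $\ker\mu$ onto $\ker\lambda$. In (3), use $\pi^{-1}\pi'$.
\end{proof}

\subsection{Chains of opposite flags}
A \emph{flag} is a chain $F_1\subset\cdots\subset F_n=\Z^n$ of direct summands, where $F_i$ has rank $i$. Two flags $F,F'$ are \emph{opposite} if $F_i\oplus F'_{n-i}=\Z^n$ for $1\leq i<n$.

\begin{lemma}\label{lem:chain}
If $\ell(n)\leq k$, then any two flags are the ends of a sequence of $k$ flags in which consecutive terms are opposite.
\end{lemma}

\begin{proof}
Write $g\in\SL_n(\Z)$ as an alternating product $u_1\cdots u_k$. Let $E^j$ be the coordinate flag fixed by the group $U^\pm$ from which $u_j$ is taken. The flags $u_1\cdots u_jE^j=u_1\cdots u_{j-1}E^j$, for $1\leq j\leq k$, form such a sequence from $E^1$ to $gE^k$. The lemma follows because $\SL_n(\Z)$ acts transitively on flags.
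\end{proof}

\begin{proposition}\label{prop:lower}
We have $\ell(n)\geq4$ for all $n$. Moreover, $\ell(3)\geq6$ and $\ell(5)\geq5$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:distance}, we can choose two flags $F,F'$ with $F_i=F_i'$ for $i\geq2$, such that in $P=F_2$ we have
\[
    F_1=\ker\lambda,\qquad F_1'=\ker\lambda',\qquad d(\lambda,\lambda')>5.
\]
We show in each case that the sequence given by Lemma~\ref{lem:chain} cannot exist. Distances between linear forms always refer to their restrictions to $P$. If $A$ is opposite to $F$ and $A_{n-1}=\ker\alpha$ with $\alpha$ primitive, then $\alpha$ takes the value $\pm1$ on a generator of $F_1$. So $\lambda,\alpha$ is a basis of $P^*$, and
\begin{equation}\label{eq:end}
    d(\lambda,\alpha)\leq1.
\end{equation}
The same holds for $F'$ and $\lambda'$.

\textbf{Case 1:} $k=3$. A sequence $F,A,F'$ gives $d(\lambda,\lambda')\leq2$ by \eqref{eq:end}.

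\textbf{Case 2:} $n=3$ and $k=5$. Let the sequence be $F,A,C,A',F'$, with $A_2=\ker\alpha$ and $A_2'=\ker\alpha'$. Both $A_1$ and $A_1'$ are complementary to $P$ and to $C_2$. The projections $\pi,\pi'\colon P\to C_2$ along $A_1$ and $A_1'$ are therefore isomorphisms, and they agree on $P\cap C_2\neq0$. On $P$ we have $\alpha=\alpha\circ\pi$ and $\alpha'=\alpha'\circ\pi'$. Both $\alpha$ and $\alpha'$ take values $\pm1$ on a generator of $C_1$. Parts (2) and (3) of Lemma~\ref{lem:distance} give
\[
    d(\alpha,\alpha')\leq d(\alpha\circ\pi,\alpha'\circ\pi)+d(\alpha'\circ\pi,\alpha'\circ\pi')\leq2.
\]
Hence $d(\lambda,\lambda')\leq4$ by \eqref{eq:end}.

\textbf{Case 3:} $n=5$ and $k=4$. Let the sequence be $F,A,A',F'$. As $A$ and $A'$ are opposite, there are coordinates $y_1,\ldots,y_5$ on $\Z^5$ in which $A_{5-i}$ is cut out by the first $i$ coordinates and $A'_{5-i}$ by the last $i$. For $i=2,3,4$, it follows that both $y_1,\ldots,y_i$ and $y_{6-i},\ldots,y_5$ restrict to bases of $F_i^*$. On $F_4$ we thus have a relation
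\[
    y_5=\varepsilon y_1+m_2y_2+m_3y_3+m_4y_4,\qquad\varepsilon=\pm1,\quad m_i\in\Z.
\]
Put $\mu=\varepsilon y_1+m_2y_2$ and $\mu'=y_5-m_4y_4$. These forms agree on $Q=F_3\cap\ker y_3$. Lemma~\ref{lem:distance}(2), applied to generators of $P\cap\ker y_2$ and $P\cap\ker y_4$, gives $d(y_1,\mu)\leq1$ and $d(\mu',y_5)\leq1$.

Inside $F_3$, each of the lines $\{y_1=y_2=0\}$ and $\{y_4=y_5=0\}$ is complementary to both $P$ and $Q$. Let $\pi,\pi'\colon P\to Q$ be the projections along them. These isomorphisms agree on $P\cap Q\neq0$. On $P$ we have $\mu=\mu\circ\pi$ and $\mu'=\mu'\circ\pi'=\mu\circ\pi'$, so $d(\mu,\mu')\leq1$ by Lemma~\ref{lem:distance}(3). With \eqref{eq:end}, the chain $\lambda,y_1,\mu,\mu',y_5,\lambda'$ shows that $d(\lambda,\lambda')\leq5$.

Each case contradicts the choice of $\lambda$ and $\lambda'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:length}]
We combine Lemma~\ref{lem:rank}, Corollary~\ref{cor:upper} and Proposition~\ref{prop:lower}. They give $4\leq\ell(n)\leq\ell(6)\leq4$ for $n\geq6$, then $5\leq\ell(5)\leq\ell(4)\leq5$, and finally $6\leq\ell(3)\leq7$.
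\end{proof}

\section{Applications}\label{sec:applications}

\subsection{Elementary and unipotent matrices}

\begin{proof}[Proof of Theorem~\ref{thm:width}]
A unitriangular $3\times3$ matrix is a product of three elementary matrices, so (i) follows from $\ell(3)\leq7$.

For $n\geq4$, write $g=u_1v_1u_2v_2u_3$ with $u_i\in U^+$ and $v_i\in U^-$. Then
\[
    g=(u_1v_1u_1^{-1})\cdot\bigl((u_1u_2)v_2(u_1u_2)^{-1}\bigr)\cdot(u_1u_2u_3)
\]
is a product of three unipotent matrices. Now choose a prime $p\equiv1\pmod n$ and $\omega\in\F_p$ with $\omega^n=1\neq\omega$. Lift the scalar matrix $\omega$ to $g\in\SL_n(\Z)$. If $g=ab$ with $a,b$ unipotent, then $a\equiv\omega b^{-1}$ has the eigenvalue $\omega$ modulo $p$, which is impossible.
\end{proof}

\subsection{Simply laced Chevalley groups}
For a Chevalley group, unitriangular factorisations are defined using the unipotent radicals of two opposite Borel subgroups.

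\begin{corollary}
Let $G$ be a simply connected Chevalley group with an irreducible simply laced root system of rank at least three. Then $G(\Z)$ has a unitriangular factorisation of length five. In types $D_r$ with $r\geq6$, $E_7$ and $E_8$, it has one of length four.
\end{corollary}

\begin{proof}
Each node of the Dynkin diagram lies in a subdiagram of type $A_3$. In the types listed, each node lies in a subdiagram of type $A_5$. The corresponding subgroups are images of $\SL_4(\Z)$ and $\SL_6(\Z)$ respectively, and they generate $G(\Z)$. The proof of Lemma~\ref{lem:rank} applies with these subgroups in place of $H$.
\end{proof}

\appendix
\section{Background on cluster algebras}\label{sec:appendix}

\subsection{Seeds}
We use skew-symmetric seeds of geometric type \cite{BFZ}, except that we also record matrix entries between frozen indices. These extra entries do not affect the exchange relations.

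Let $I=\Imut\sqcup\Ifr$ be a finite set of \emph{mutable} and \emph{frozen} vertices. A \emph{seed} $(x,b)$ consists of algebraically independent generators $(x_j)_{j\in I}$ of a field over $\Q$, and an integer matrix $(b_{jk})_{j,k\in I}$ with zero diagonal, such that $b_{jk}=-b_{kj}$ whenever $j$ or $k$ is mutable. For such pairs, the \emph{quiver} has $b_{jk}$ arrows from $j$ to $k$ when $b_{jk}>0$. Write $[a]_+=\max(a,0)$, and set
\[
    P_j^\pm=\prod_{k\in I}x_k^{[\pm b_{jk}]_+},\qquad Y_j=P_j^+/P_j^-=\prod_{k\in I}x_k^{b_{jk}}.
\]
\emph{Mutation} at $a\in\Imut$ replaces $x_a$ by $x_a'=(P_a^++P_a^-)/x_a$, and replaces $b$ by
\[
    b_{jk}'=\begin{cases}
        -b_{jk}&\text{if }a\in\{j,k\},\\
        b_{jk}+[b_{ja}]_+[b_{ak}]_+-[-b_{ja}]_+[-b_{ak}]_+&\text{otherwise}.
    \end{cases}
\]
The \emph{upper cluster algebra} over $\C$ is the intersection of the rings $\C[x_j^{\pm1}:j\in I]$ over all seeds obtained by mutations.

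A seed defines two kinds of valuations on $\Q(x)$. For a prime $p$, the valuation $\ord_p$ of a Laurent polynomial is the least $p$-adic valuation of its coefficients. For a frozen vertex $f$, the valuation $\ord_f$ is the order of vanishing along $x_f=0$.

\begin{lemma}\label{lem:valuations}
Let $(x',b')$ be the mutation of $(x,b)$ at $a$.
\begin{enumerate}
    \item The two seeds define the same valuations $\ord_p$ and $\ord_f$.
    \item For each frozen $f$, we have $\ord_f(Y_f'-Y_f)>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The polynomial $P=P_a^++P_a^-$ is divisible by no frozen variable. It is also divisible by no prime, provided that $a$ is not an isolated vertex; none of our quivers has one. For $\psi_r\in\Q(x_j:j\neq a)$, we have $\sum\psi_rx_a^r=\sum\psi_rP^r(x_a')^{-r}$. In either seed, the valuation of this element is the least valuation of the $\psi_r$. This proves (1).

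If $b_{fa}=0$, then $Y_f'=Y_f$. If $b_{fa}>0$, then $x_f\mid P_a^-$ and $Y_f'=Y_f(P_a^+/P)^{b_{fa}}$. If $b_{fa}<0$, then $x_f\mid P_a^+$ and $Y_f'=Y_f(P_a^-/P)^{b_{fa}}$. Since $\ord_fY_f=0$, this proves (2).
\end{proof}

\subsection{Extended affine types}
The quivers of types $E_7^{(1,1)}$ and $E_8^{(1,1)}$ are connected, have nine and ten vertices respectively, and have finite mutation classes.

\begin{theorem}\label{thm:FT}
Suppose that the mutable part of the quiver of a seed $\Sigma$ has type $E_7^{(1,1)}$ or $E_8^{(1,1)}$.
\begin{enumerate}
    \item In every seed obtained from $\Sigma$ by mutations, $|b_{jk}|\leq2$ for all mutable $j,k$.
    \item Let $f$ be a frozen vertex adjacent to some mutable vertex. Then some seed obtained from $\Sigma$ by mutations has mutable vertices $s,t$ with $b_{st}=2$ for which the condition $b_{fs}=-b_{ft}\geq0$ fails.
\end{enumerate}
\end{theorem}

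Part (1) holds for every connected mutation-finite quiver with at least three vertices \cite[Corollary~8]{DO}. The condition in (2) is the \emph{annulus property} of Felikson--Tumarkin. They prove that attaching a non-isolated frozen vertex to a quiver of either type gives an infinite mutation class \cite[Proposition~1.7]{FT}. They also prove that, when the mutable part is mutation-finite, the class is finite if the annulus property holds for every double arrow in every seed \cite[Theorem~1.11]{FT}. Together these give (2).

\begin{thebibliography}{GKSS25}

\bibitem[BFZ05]{BFZ}
A.~Berenstein, S.~Fomin and A.~Zelevinsky, \emph{Cluster algebras III: upper bounds and double Bruhat cells}, Duke Math. J. \textbf{126} (2005), 1--52.

\bibitem[CK83]{CK83}
D.~Carter and G.~Keller, \emph{Bounded elementary generation of $\SL_n(\mathcal O)$}, Amer. J. Math. \textbf{105} (1983), 673--687.

\bibitem[CK84]{CK84}
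D.~Carter and G.~Keller, \emph{Elementary expressions for unimodular matrices}, Comm. Algebra \textbf{12} (1984), 379--389.

\bibitem[CW75]{CW}
G.~Cooke and P.~J.~Weinberger, \emph{On the construction of division chains in algebraic number rings, with applications to $\SL_2$}, Comm. Algebra \textbf{3} (1975), 481--524.

\bibitem[DV88]{DV}
R.~K.~Dennis and L.~N.~Vaserstein, \emph{On a question of M.~Newman on the number of commutators}, J. Algebra \textbf{118} (1988), 150--161.

\bibitem[DO08]{DO}
H.~Derksen and T.~Owen, \emph{New graphs of finite mutation type}, Electron. J. Combin. \textbf{15} (2008), R139.

\bibitem[dSGZ26]{dSGZ}
A.~de Saint Germain and R.~Zhang, \emph{Positive integral points on Mordell--Schinzel surfaces}, arXiv preprint, 2026.

\bibitem[EF97]{EF}
D.~B.~A.~Epstein and K.~Fujiwara, \emph{The second bounded cohomology of word-hyperbolic groups}, Topology \textbf{36} (1997), 1275--1289.

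\bibitem[FT21]{FT}
A.~Felikson and P.~Tumarkin, \emph{Cluster algebras of finite mutation type with coefficients}, arXiv:2110.12917.

\bibitem[FST08]{FST}
S.~Fomin, M.~Shapiro and D.~Thurston, \emph{Cluster algebras and triangulated surfaces. Part I: cluster complexes}, Acta Math. \textbf{201} (2008), 83--146.

\bibitem[GKSS25]{GKSS}
E.~Gorsky, S.~Kim, T.~Scroggin and J.~Simental, \emph{Splicing braid varieties}, arXiv:2505.08211.

\bibitem[GM84]{GM}
R.~Gupta and M.~R.~Murty, \emph{A remark on Artin's conjecture}, Invent. Math. \textbf{78} (1984), 127--130.

\bibitem[HB86]{HB}
D.~R.~Heath-Brown, \emph{Artin's conjecture for primitive roots}, Quart. J. Math. Oxford (2) \textbf{37} (1986), 27--38.

\bibitem[KPV22]{KPV}
B.~Kunyavski\u{\i}, E.~Plotkin and N.~Vavilov, \emph{Bounded generation and commutator width of Chevalley groups: function case}, arXiv:2204.10951.

\bibitem[Mor52]{Mordell}
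L.~J.~Mordell, \emph{The congruence $ax^3+by^3+c\equiv0\pmod{xy}$, and integer solutions of cubic equations in three variables}, Acta Math. \textbf{88} (1952), 77--83.

\bibitem[Nic18]{Nica}
B.~Nica, \emph{On bounded elementary generation for $\SL_n$ over polynomial rings}, Israel J. Math. \textbf{225} (2018), 403--410.

\bibitem[Sch15]{Schinzel}
A.~Schinzel, \emph{On the congruence $f(x)+g(y)+c\equiv0\pmod{xy}$ (completion of Mordell's proof)}, Acta Arith. \textbf{167} (2015), 347--374.

\bibitem[SW21]{SW}
L.~Shen and D.~Weng, \emph{Cluster structures on double Bott--Samelson cells}, Forum Math. Sigma \textbf{9} (2021), e66.

\bibitem[Tav91]{Tavgen}
O.~I.~Tavgen, \emph{Bounded generation of Chevalley groups over rings of algebraic $S$-integers}, Math. USSR-Izv. \textbf{36} (1991), 101--128.

\bibitem[vdK82]{vdK}
W.~van der Kallen, \emph{$\SL_3(\C[X])$ does not have bounded word length}, Lecture Notes in Math. \textbf{966}, Springer, 1982, 357--361.

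\bibitem[VSS12]{VSS}
N.~A.~Vavilov, A.~V.~Smolensky and B.~Sury, \emph{Unitriangular factorizations of Chevalley groups}, J. Math. Sci. \textbf{183} (2012), 584--599; arXiv:1107.5414.

\bibitem[Vse14]{Vsemirnov}
M.~Vsemirnov, \emph{Short unitriangular factorizations of $\SL_2(\Z[1/p])$}, Q. J. Math. \textbf{65} (2014), 279--290.

\end{thebibliography}

\end{document}
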